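\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amssymb,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Cu}{\mathcal{U}}
\newcommand{\Co}{\mathcal{O}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Br}{\mathrm{Br}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Specialization of birational boundedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that birational boundedness and stable birational boundedness specialize in smooth proper families. More precisely, every birationally bounded set of varieties lies in one that is closed under smooth limits. Birational boundedness also specializes to fibers with any number of isolated hypersurface singularities of bounded Milnor number. It does not specialize to fourfolds with non-isolated canonical double points.
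\end{abstract}

\maketitle

All schemes are defined over $\bC$ unless another field is named, and varieties are integral.

\section{Introduction}

By a theorem of Kontsevich and Tschinkel \cite{KT19}, the birational type of the generic fiber of a smooth proper family determines that of the special fiber. Nicaise and Shinder \cite{NS19} proved this for stable birational types, and de Fernex and Fusi \cite{dFF13} had earlier treated rationality of threefolds. In particular, if the very general fibers are all birational to one variety, then so is the special fiber.

Suppose instead that the very general fibers are birational to members of a fixed bounded family. Then new birational types appear in the limit, as when plane quartics specialize to a hyperelliptic curve. Are all these limits birationally bounded? They need not be bounded up to isomorphism, since $\bP^1\times\bP^1$ specializes to every Hirzebruch surface $\mathbb{F}_{2k}$.

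Jiao \cite{Jia23} proved birational boundedness of the components of the special fiber for locally stable Fano and polarised log Calabi--Yau fibrations with bounded general fiber. That theorem needs the log canonical divisor to be anti-ample or trivial on the whole family. Our first result answers the question above with no assumption on the canonical divisor or on a polarisation. It also bounds limits of limits.

\begin{thm}\label{main smooth}
Let $\sC$ be a birationally bounded set of varieties of dimension $n$. Then there is a birationally bounded set $\overline{\sC}\supset\sC$ of varieties of dimension $n$ with the following properties. Let $f:X\to C$ be a smooth proper morphism with connected fibers onto a smooth curve.
\begin{enumerate}
\item If uncountably many fibers of $f$ are birational to members of $\overline{\sC}$, then every fiber is.
\item If uncountably many fibers of $f$ are stably birational to members of $\overline{\sC}$, then every fiber is. Here the dimension of $X$ is arbitrary.
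\end{enumerate}
\end{thm}

Birational types do not specialize to singular fibers. A cubic surface degenerates to a cone over an elliptic curve, and rationality can be lost even at terminal singularities \cite{Tot16,Per17}. Boundedness is more robust.

\begin{thm}\label{main singular}
Fix natural numbers $n\geq 2$ and $\mu$, and a birationally bounded set $\sC$ of varieties of dimension $n$. Consider all proper morphisms $f:X\to C$ from a variety onto a smooth curve, and all closed points $0\in C$, such that
\begin{itemize}
\item uncountably many fibers of $f$ are varieties birational to members of $\sC$, and
\item the scheme $X_0$ is a variety, and each of its singular points is an isolated hypersurface singularity of Milnor number at most $\mu$.
\end{itemize}
Then the varieties $X_0$ are birationally bounded.
\end{thm}

The number of singular points is not restricted. Combining this with the boundedness of Fano varieties \cite{Bir21} gives the following.

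\begin{cor}\label{Fano}
Fix natural numbers $n\geq 2$ and $\mu$, and a real number $\epsilon>0$. Consider flat proper families over smooth curves whose very general fibers are birational to $\epsilon$-lc Fano $n$-folds. Their integral fibers with at worst isolated hypersurface singularities of Milnor number at most $\mu$ are birationally bounded.
\end{cor}

Theorem \ref{main singular} does not extend to non-isolated singularities, even very mild ones.

\begin{thm}\label{main example}
There is a sequence of flat projective families of fourfolds $X^{(k)}\to\bA^1$ such that
\begin{itemize}
\item the fibers over $t\neq 0$ are smooth and rational,
\item the fiber $X^{(k)}_0$ has canonical hypersurface singularities of multiplicity two, and
\item the fibers $X^{(k)}_0$ are not stably birationally bounded.
\end{itemize}
\end{thm}

The proofs of Theorems \ref{main smooth} and \ref{main singular} compute the specialization map of \cite{KT19} twice: on the given family, and on a birational model pulled back from one of finitely many semistable families. Pulling back a fixed semistable family to bound toroidal divisors is the technique of \cite{Jia23}, and it rests on \cite{AK00,ALT19}. Specialization maps were computed on toroidal models in \cite{NO21}. In our situation the divisor $X_0$ need not be toroidal over the bounded model, so we only locate its birational type there. The bounds obtained are not explicit.

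\section{Preliminary}

\subsection{Notation and basic definitions}

We write $[V]$ for the birational type of a variety $V$, and we regard a set of varieties as a set of birational types. Let $\mathrm{Burn}_n$ be the free abelian group on the birational types of dimension $n$. If $\dim V\leq n$, put
$$\langle V\rangle_n=[V\times\bP^{n-\dim V}].$$

Curves are smooth and connected, and carry a marked closed point $0$. A \emph{base change} is a non-constant morphism of such curves that preserves the marked points. We freely shrink a curve around $0$. A statement holds \emph{after every sufficiently large base change} if there is a base change $C_1\to C$ such that it holds over every $C'\to C$ that factors through $C_1$. Finitely many base changes are dominated by a single one, so finitely many such statements can be arranged at once.

Let $X\to C$ be a dominant morphism from a variety. A \emph{log resolution} of $X$ is a proper birational morphism $Z\to X$ such that $Z$ is smooth and the fiber $Z_0$ has simple normal crossing support. Its \emph{strata} are the irreducible components of the intersections of one or more components of $Z_0$. If the generic fiber of $X\to C$ is geometrically integral, then every base change of $X$ is again a variety, and it has the same fiber over $0$.

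\begin{defn}
A set $\sC$ of varieties is \emph{birationally bounded with $m$ parameters} if there is a morphism of projective schemes $\Cu\to S$, with $\dim S\leq m$, such that every member of $\sC$ is birational to an integral closed fiber. For $m=-1$ this means that $\sC$ is empty. We call $\sC$ \emph{birationally bounded} if this holds for some $m$. A set is \emph{stably birationally bounded} if its members are stably birational to members of a birationally bounded set.
\end{defn}

Any projective family over a base of finite type can be stratified and compactified, so this is the usual notion. We write $\sC_n(\Cu/S)$ for the set of birational types of all integral closed fibers of $\Cu\to S$ of dimension $n$.

\begin{lemma}\label{components}
Let $\mathcal{Z}\to T$ be a morphism of schemes of finite type. Let $V$ range over the irreducible components, of dimension at most $n$, of the reduced closed fibers. Then the types $\langle V\rangle_n$ are birationally bounded with $\dim T$ parameters.
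\end{lemma}

\begin{proof}
We may assume that $\mathcal{Z}$ and $T$ are affine and that $T$ is integral. By Noetherian induction we may shrink $T$. After a finite cover of $T$, the components of the reduced generic fiber are geometrically integral. After shrinking again, their closures have geometrically integral fibers of constant dimension, and these fibers are the components of the fibers of $\mathcal{Z}\to T$. Multiply each closure of relative dimension at most $n$ by the appropriate projective space, and compactify.
\end{proof}

The next lemma uses the standard identification of a very general fiber with the geometric generic fiber, see \cite[Lemma 2.1]{Via13}.

\begin{lemma}\label{generic fiber}
Let $\Cu\to S$ be a morphism of projective schemes, and let $X\to C$ be a dominant morphism from a variety. Suppose that uncountably many fibers $X_c$ are varieties birational to members of $\sC_n(\Cu/S)$. Then after a base change there is a morphism $C\to S$ such that the generic fiber of $\Cu\times_SC\to C$ is geometrically integral of dimension $n$, and is birational over $\bC(C)$ to the generic fiber of $X$. The same holds with ``stably birational'' in both places.
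\end{lemma}

\begin{proof}
Choose a countable algebraically closed field $k\subset\bC$ over which both morphisms are defined. One of the given points $c$ is not defined over $k$, so it gives an embedding $k(C)\subset\bC$. Let $\Omega$ be an algebraic closure of $\bC(C)$. The fields $\bC$ and $\Omega$ are algebraically closed and have the same transcendence degree over $k(C)$. Hence there is an isomorphism $\sigma:\bC\to\Omega$ over $k(C)$.

Let $X_c$ be birational, or stably birational, to the integral $n$-dimensional fiber $\Cu_s$. Extension of scalars along $\sigma$ turns $X_c$ into the geometric generic fiber of $X$. It turns $\Cu_s$ into the fiber over a point of $S(\Omega)$. This point and the birational map are defined over a finite extension of $\bC(C)$. Normalize $C$ in this extension and mark a point above $0$. The point of $S$ extends to a morphism from the new curve, because $S$ is projective.
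\end{proof}

\subsection{The specialization map}

Let $X\to C$ be a dominant morphism from a variety of dimension $n+1$, and let $g:Z\to X$ be a log resolution. For a closed point $x\in X_0$, define elements of $\mathrm{Burn}_n$ by
$$\rho(X)=\sum_{V}(-1)^{n-\dim V}\langle V\rangle_n,\qquad
\rho_x(X)=\sum_{g(V)=\{x\}}(-1)^{n-\dim V}\langle V\rangle_n,$$
where $V$ runs over the strata of $Z$.

\begin{thm}[{\cite[Theorem 4]{KT19}}]\label{KT}
The alternating sum
$$\sum_V(-1)^{n-\dim V}\,[V\times\bP^{n-\dim V}\to X_0],$$
taken in the free abelian group on varieties over $X_0$ up to birational equivalence over $X_0$, is independent of the log resolution.
\end{thm}

The morphisms to $X_0$ here need not be dominant. Forgetting them shows that $\rho(X)$ is well defined. Keeping only the terms with image $\{x\}$ shows that $\rho_x(X)$ is well defined.

\begin{lemma}\label{invariance}
Let $X$ and $X'$ be varieties dominating $C$.
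\begin{enumerate}
\item If they are proper over $C$ and birational over $C$, then $\rho(X)=\rho(X')$.
\item If $(X,x)$ and $(X',x')$ have a common \'etale neighborhood over $C$, then $\rho_x(X)=\rho_{x'}(X')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a common log resolution. For (2), we may assume that there is an \'etale morphism $(X',x')\to(X,x)$. If $Z\to X$ is a log resolution, then so is $Z'=Z\times_XX'\to X'$. The strata of $Z'$ are the components of the preimages of the strata of $Z$. The fiber of $Z'$ over $x'$ maps isomorphically to the fiber of $Z$ over $x$, and this identifies the strata contained in the two fibers.
\end{proof}

\section{Semistable families and their pull-backs to curves}

\subsection{Semistable reduction}

Let $h:W\to T$ be a surjective morphism of smooth projective varieties with connected fibers, and let $B\subset T$ be a simple normal crossing divisor. We call $h$ \emph{semistable} with respect to $B$ if $D=h^*B$ is a reduced simple normal crossing divisor and the following holds. At every closed point $w\in W$ there are local parameters $x_j$ on $W$, and local parameters $u_1,\dots,u_m$ on $T$ at $h(w)$, such that
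\begin{equation}\label{local form}
B=\{u_1\cdots u_r=0\},\qquad h^*u_i=\prod_{j\in I_i}x_j\quad(1\leq i\leq m).
\end{equation}
Here the sets $I_i$ are non-empty and disjoint, and $|I_i|=1$ for $i>r$. Such a morphism is flat, and it is smooth over $T\setminus B$.

This condition is usually stated in formal coordinates. Since the components of $B$ and $D$ are smooth, one obtains algebraic parameters by taking local equations of these components and absorbing a unit into one variable of each $I_i$.

\begin{thm}[{\cite{AK00}, \cite[Theorem 4.7]{ALT19}}]\label{ssr}
Let $U\to S$ be a surjective morphism of projective varieties with geometrically integral generic fiber. Then there are a projective, generically finite, surjective morphism $T\to S$, a projective birational morphism from a variety $W$ to the main component of $U\times_ST$, and a divisor $B\subset T$, such that $W\to T$ is semistable with respect to $B$.
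\end{thm}

For a set $J$ of components of $D$, let $D_J$ be their intersection, with $D_\emptyset=W$. The following lemma is the version, for all strata, of the description of toroidal divisors in \cite[Section 3]{Jia23}.

\begin{lemma}\label{pull back}
Let $h:W\to T$ be semistable with respect to $B$. Let $\gamma:C\to T$ be a morphism with $\gamma(C\setminus\{0\})\cap B=\emptyset$, and put $s=\gamma(0)$. Then $W_C=W\times_TC$ has a log resolution in which every stratum is birational to $V\times\bP^a$, for some $a\geq 0$ and some irreducible component $V$ of some $W_s\cap D_J$.
\end{lemma}

\begin{proof}
If $s\notin B$, then $W_C$ is smooth over $C$ and there is nothing to prove. Assume that $s\in B$. Fix $w\in W_s$ and parameters as in (\ref{local form}), and let $\tau$ be a local parameter of $C$ at $0$. For $i\leq r$ write $\gamma^*u_i=\varepsilon_i\tau^{a_i}$, with $\varepsilon_i$ a unit and $a_i\geq 1$. Divide one variable of $I_i$ by $\varepsilon_i$. Then a Zariski neighborhood of $w$ in $W_C$ is \'etale over $N\times\bA^l$ for some $l$, where
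$$N=\Big\{\prod_{j\in I_i}x_j=\tau^{a_i}\ \text{ for }1\leq i\leq r\Big\}.$$

The scheme $N$ is a complete intersection, flat over the $\tau$-line, with reduced special fiber. Its open subset $\{\tau\neq0\}$ is a torus. So $N$ is a normal affine toric variety with boundary $\{\tau=0\}$, and $W_C\setminus W_s\subset W_C$ is a toroidal embedding without self-intersection. A boundary orbit of $N$ is determined by the set of coordinates $x_j$ that vanish on it. Therefore each toroidal stratum in $W_s$ is dense in an irreducible component of some $W_s\cap D_J$.

By \cite[Chapter II, \S 2]{KKMS73}, a nonsingular subdivision of the associated cone complex gives a log resolution $Z\to W_C$. Over the chart above, it is the pull-back of a proper birational toric morphism $N'\to N$. Each orbit of $N'$ maps to an orbit of $N$ by a surjective homomorphism of tori. Its kernel is connected, because both tori are quotients of the big torus by subtori. Hence the homomorphism splits. It follows that each stratum of $Z$ is birational to the product of a torus and a toroidal stratum in $W_s$.
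\end{proof}

\subsection{Models with bounded strata}

The drop in the number of parameters in the next statement is what will allow us to iterate limits.

\begin{prop}\label{bounded strata}
Let $\Cu\to S$ be a morphism of projective schemes with $\dim S\leq m$, and fix $n$. There is a set $\sD$ of $n$-dimensional birational types, birationally bounded with $m-1$ parameters, with the following property.

Let $C\to S$ be a morphism such that the generic fiber of $\Cu\times_SC\to C$ is geometrically integral of dimension $n$, and let $Y$ be the closure of this generic fiber. Then after every sufficiently large base change, $Y$ has a log resolution all of whose strata $V$ satisfy
$$\langle V\rangle_n\in\sC_n(\Cu/S)\cup\sD.$$
\end{prop}

\begin{proof}
We use Noetherian induction on $S$. We may assume that $S$ is integral, and we may disregard the curves that map into a fixed proper closed subset.

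The points of $S$ whose fiber is geometrically integral of dimension $n$ form a constructible set. If this set is not dense, we are done by induction. Otherwise it contains the generic point. Apply Theorem \ref{ssr} to the closure of the generic fiber of $\Cu\to S$. We get $T\to S$, a semistable morphism $h:W\to T$ with divisors $B$ and $D$, and a morphism $W\to\Cu\times_ST$.

Since $T\to S$ is proper and generically finite, there is a dense open subset $S^\circ\subset S$ whose preimage $T^\circ\subset T$ has the following properties:
\begin{itemize}
\item $T^\circ\cap B=\emptyset$, and
\item over every point of $T^\circ$, the map $W\to\Cu\times_ST$ induces a birational morphism between geometrically integral fibers of dimension $n$.
\end{itemize}
Let $\sD_1$ be the set of types $\langle V\rangle_n$, where $V$ is an irreducible component of $W_s\cap D_J$ for some $J$ and some closed point $s\in T\setminus T^\circ$. We have $\dim(T\setminus T^\circ)\leq m-1$. By Lemma \ref{components}, $\sD_1$ is birationally bounded with $m-1$ parameters. Let $\sD$ be the union of $\sD_1$ and the set given by induction for $S\setminus S^\circ$.

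Suppose that the image of $C$ meets $S^\circ$. After every sufficiently large base change, $C\to S$ lifts to a morphism $\gamma:C\to T$. Shrink $C$ so that $\gamma(C\setminus\{0\})\subset T^\circ$. The scheme $W_C$ is flat over $C$ with integral generic fiber, so it is a variety. The induced morphism $W_C\to Y$ is proper and birational.

If $\gamma(0)\in T^\circ$, then $W_C\to Y$ is a log resolution. Its only stratum is $W_{\gamma(0)}$, whose type lies in $\sC_n(\Cu/S)$. If $\gamma(0)\notin T^\circ$, then Lemma \ref{pull back} gives a log resolution of $W_C$, and hence of $Y$, all of whose strata $V$ satisfy $\langle V\rangle_n\in\sD_1$.
\end{proof}

\section{Isolated hypersurface singularities}

In this section we bound the local terms $\rho_x$. The first step is a relative form of finite determinacy, proved by Tougeron's implicit function argument \cite{Tou68}.

\begin{lemma}\label{determinacy}
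Let $X\to C$ be a dominant morphism from a variety of dimension $n+1\geq 3$. Suppose that $X_0$ has an isolated hypersurface singularity of Milnor number at most $\mu$ at a singular point $x$. Then after a base change there are
\begin{itemize}
\item a flat family $Y\subset\bP^{n+1}\times C$ of hypersurfaces of degree at most $3\mu$, with geometrically integral generic fiber, and
\item a closed point $y\in Y_0$,
\end{itemize}
such that $(X,x)$ and $(Y,y)$ have a common \'etale neighborhood over $C$.
\end{lemma}

\begin{proof}
Let $A=\bC\langle t\rangle$ be the henselization of $\Co_{C,0}$. Let $R=\bC\langle t,z_1,\dots,z_{n+1}\rangle$ be the ring of algebraic power series, with maximal ideal $\mathfrak m$. Lifting generators of the maximal ideal of $\Co_{X_0,x}$ gives a surjection of $A$-algebras $R\to\Co^h_{X,x}$. By flatness and Nakayama's lemma, its kernel is generated by one element $F$. Put $F_i=\partial F/\partial z_i$ and $J=(F_1,\dots,F_{n+1})$. Since $x$ is singular on $X_0$, we have $J\subset\mathfrak m$.

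The ring $R/(J,t)$ has length at most $\mu$, so $(z)^{\mu}\subset(J,t)$ and $(z)^{3\mu}\subset(J^3,t)$. Since $A$ is henselian, $R/J^3$ is a finite $A$-module. By Nakayama's lemma it is generated by the monomials in $z$ of degree less than $3\mu$. Hence there is a polynomial $P\in A[z]$ of degree at most $3\mu$ such that
$$P-F=\sum_{i,j}b_{ij}F_iF_j,\qquad b_{ij}\in J.$$

Write
$$F(t,z+\xi)=F+\sum_kF_k\xi_k+\sum_{k,l}G_{kl}(t,z,\xi)\,\xi_k\xi_l,$$
where the $G_{kl}$ are algebraic power series. Substitute $\xi_k=\sum_jc_{kj}F_j$, with unknowns $c_{kj}$. Then $F(t,z+\xi)=P$ as soon as
$$c_{ij}+\sum_{k,l}c_{ki}c_{lj}G_{kl}(t,z,\xi)=b_{ij}\qquad\text{for all }i,j.$$
This system holds at $t=z=c=0$, where its Jacobian with respect to $c$ is the identity. By the implicit function theorem for algebraic power series, it has a solution with $c_{ij}\in\mathfrak m$. Then $\xi_k\in\mathfrak m^2$, so $z\mapsto z+\xi$ is an $A$-automorphism of $R$. It carries $F$ to $P$. Thus $\Co^h_{X,x}\cong R/(P)$ over $A$.

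After an \'etale base change, the coefficients of $P$ are regular functions on $C$. The isomorphism then gives a common \'etale neighborhood of $(X,x)$ and of the hypersurface $\{P=0\}\subset\bA^{n+1}\times C$ at $y=(0,0)$. Such a neighborhood persists under any further base change.

Note that $P(0,z)\neq0$. After a further base change, Gauss's lemma lets us write $P$ as a product of primitive polynomials in $\Co_{C,0}[z]$ that are irreducible over $\overline{\bC(C)}$. An isolated hypersurface singularity of dimension $n\geq2$ is normal, so $P(0,z)$ is irreducible in $\bC\langle z\rangle$. Hence exactly one of the factors vanishes at $y$. Its homogenization defines the required family $Y$ over a neighborhood of $0$.
\end{proof}

\begin{prop}\label{local terms}
For $n\geq2$ and $\mu\geq1$ there is a birationally bounded set $\sH_{n,\mu}$ of $n$-dimensional types with the following property. If $X\to C$ and $x$ are as in Lemma \ref{determinacy}, then after every sufficiently large base change, $\rho_x(X)$ is an integral linear combination of members of $\sH_{n,\mu}$.
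\end{prop}

\begin{proof}
For $1\leq e\leq3\mu$, let $\Cu_e\to S_e=|\Co_{\bP^{n+1}}(e)|$ be the universal hypersurface. Let $\sD_e$ be the set that Proposition \ref{bounded strata} attaches to it, and put
$$\sH_{n,\mu}=\bigcup_{e\leq3\mu}\big(\sC_n(\Cu_e/S_e)\cup\sD_e\big).$$
The family $Y$ of Lemma \ref{determinacy} is a pull-back of some $\Cu_e$. So after every sufficiently large base change it has a log resolution whose strata $V$ satisfy $\langle V\rangle_n\in\sH_{n,\mu}$. Compute $\rho_y(Y)$ on this resolution. By Lemma \ref{invariance}(2), $\rho_x(X)=\rho_y(Y)$.
\end{proof}

\section{Proof of the main theorems}

\begin{lemma}\label{closure}
Every birationally bounded set $\sC$ of $n$-dimensional varieties lies in a birationally bounded set $\overline{\sC}$ of $n$-dimensional varieties with the following property.

Let $X\to C$ be a dominant morphism from a variety, uncountably many of whose fibers are varieties birational (respectively, stably birational) to members of $\overline{\sC}$. Then after every sufficiently large base change, $X$ is birational (respectively, stably birational) over $C$ to a smooth variety $Z$ of dimension $n+1$ such that
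\begin{itemize}
\item $Z$ is proper over $C$ and $Z_0$ has simple normal crossing support, and
\item $\langle V\rangle_n\in\overline{\sC}$ for every stratum $V$ of $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\Cu_0\to S_0$ with $\sC\subset\sC_n(\Cu_0/S_0)$, and let $m=\dim S_0$. Suppose that $\Cu_i\to S_i$ has been chosen, with $\dim S_i\leq m-i$. Let $\sD_i$ be the set given by Proposition \ref{bounded strata}. If $i<m$, choose $\Cu_{i+1}\to S_{i+1}$ such that
$$\dim S_{i+1}\leq m-i-1\quad\text{and}\quad\sD_i\subset\sC_n(\Cu_{i+1}/S_{i+1}).$$
The last set $\sD_m$ is empty. Hence
$$\overline{\sC}=\bigcup_{i=0}^m\sC_n(\Cu_i/S_i)$$
is birationally bounded and contains every $\sD_i$.

Given $X$, there is an index $i$ such that uncountably many fibers are birational, or stably birational, to members of $\sC_n(\Cu_i/S_i)$. Lemma \ref{generic fiber} gives a morphism $C\to S_i$ after a base change. Take for $Z$ the log resolution provided by Proposition \ref{bounded strata}.
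\end{proof}

\begin{proof}[Proof of Theorem \ref{main smooth}]
Take $\overline{\sC}$ as in Lemma \ref{closure}, and mark any closed point $0\in C$. A base change preserves the smoothness of $f$ and does not change $X_0$. So we may assume that $X\times\bP^a$ is birational over $C$ to $Z\times\bP^b$, with $Z$ as in that lemma. In case (1) we have $a=b=0$.

Both varieties are their own log resolutions. By Lemma \ref{invariance}(1),
$$[X_0\times\bP^a]=\sum_V(-1)^{n-\dim V}\langle V\rangle_{n+b}\qquad\text{in }\mathrm{Burn}_{n+b},$$
where $V$ runs over the strata of $Z$. This group is free on birational types, so the type on the left occurs on the right. Thus $X_0\times\bP^a$ is birational to $(V\times\bP^{n-\dim V})\times\bP^b$ for some stratum $V$. Since $\langle V\rangle_n\in\overline{\sC}$, both statements follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main singular}]
Let $x_1,\dots,x_N$ be the singular points of $X_0$. The generic fiber of $f$ is geometrically integral, since uncountably many closed fibers are integral. Choose one base change that is sufficiently large for Lemma \ref{closure}, and for Proposition \ref{local terms} at each of the points $x_i$. It does not change $X_0$. By Lemma \ref{invariance}(1), $\rho(X)=\rho(Z)$ is then a combination of members of $\overline{\sC}$. Each $\rho_{x_i}(X)$ is a combination of members of $\sH_{n,\mu}$.

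The morphism $f$ is flat, so it is smooth at every smooth point of $X_0$. Take a log resolution of $X$ that is an isomorphism over the smooth locus of $f$. One stratum is the strict transform of $X_0$, and every other stratum maps to one of the points $x_i$. Therefore
$$[X_0]=\rho(X)-\sum_{i=1}^N\rho_{x_i}(X).$$
Since $\mathrm{Burn}_n$ is free, $[X_0]\in\overline{\sC}\cup\sH_{n,\mu}$. This set is birationally bounded and depends only on $\sC$, $n$ and $\mu$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Fano}]
By \cite[Theorem 1.1]{Bir21}, the $\epsilon$-lc Fano $n$-folds form a bounded family. Apply Theorem \ref{main singular} to this family.
\end{proof}

\begin{rem}\label{threefolds}
Let $X\to C$ be as in the birational case of Lemma \ref{closure}, with arbitrary singularities. Let $P$ be a component of $X_0$ of multiplicity one. Then $X$ is smooth over $C$ at the generic point of $P$, so after any base change $P$ defines a divisorial valuation with residue field $\bC(P)$. If its center on $Z$ is a divisor, then $[P]\in\overline{\sC}$. Otherwise $P$ is exceptional over a smooth variety, and it is ruled by \cite{Abh56}.

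A ruled rationally connected threefold is rational. Hence for $n=3$ the rationally connected components of multiplicity one are birationally bounded, whatever their singularities. The special fibers constructed in the next section are rationally connected, so this fails for $n=4$.
\end{rem}

\section{Unboundedness for non-isolated singularities}

We degenerate rational quadric surface bundles to cones over conic bundles. Degeneration to a cone is also the construction used in \cite{Tot16,Per17}. The conic bundles are those of Artin and Mumford \cite{AM72}.

For a variety $V$, let $\theta(V)$ be the order of the torsion subgroup of $H^3(\widetilde V,\bZ)$, where $\widetilde V$ is a smooth projective model. This is a stable birational invariant \cite{AM72}. It takes finitely many values on a birationally bounded set. Indeed, after stratifying the base, a projective family of varieties has a fiberwise resolution, and a smooth projective family is topologically locally trivial.

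\begin{lemma}\label{conic bundles}
For every $k\geq1$ there are a smooth projective rational surface $S$, a vector bundle $E$ of rank three, a line bundle $L$, and a quadratic form $q:E\to L$ such that
\begin{itemize}
\item $q$ has rank two along a smooth curve $\Delta\subset S$, possibly disconnected, and rank three elsewhere,
\item the conic bundle $Q=\{q=0\}\subset\bP(E)$ is a smooth threefold, and
\item $\theta(Q)\geq2^{k-1}$.
\end{itemize}
Here $\bP(E)$ is the bundle of lines in $E$.
\end{lemma}

\begin{proof}
Let $S$ be a rational elliptic surface, and let $\Delta$ be the union of $k$ smooth fibers $\Delta_1,\dots,\Delta_k$. Choose a connected \'etale double cover of each $\Delta_i$. By \cite[Theorem 1]{AM72} there is a class $\alpha_i\in\Br(\bC(S))$ of order two that ramifies only along $\Delta_i$, with this cover as residue. The residues show that the $\alpha_i$ are linearly independent over $\bZ/2$.

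The class $\alpha=\sum\alpha_i$ is represented by a quaternion algebra \cite{dJ04}. By \cite[Theorem 2]{AM72}, the corresponding conic has a model $Q\to S$ with smooth total space, whose singular fibers are pairs of distinct lines lying over $\Delta$. Its relative anticanonical embedding gives $E$, $L$ and $q$.

The kernel of $\Br(\bC(S))\to\Br(\bC(Q))$ is $\{0,\alpha\}$. The pull-back of $\alpha_i$ is unramified over $S\setminus\Delta_i$. It equals the pull-back of $\sum_{j\neq i}\alpha_j$, so it is also unramified over a neighborhood of $\Delta_i$. Hence $\Br(Q)$ contains $(\bZ/2)^{k-1}$. The threefold $Q$ is rationally connected, so $H^2(Q,\Co_Q)=0$, and $\Br(Q)$ is the torsion subgroup of $H^3(Q,\bZ)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main example}]
Fix $k$ and use the notation of Lemma \ref{conic bundles}. Let $\beta$ be the bilinear form of $q$. Choose a line bundle $M$ such that $\mathcal{H}om(M,E)$ is globally generated, and a general homomorphism $v:M\to E$. With fiber coordinates $x\in E$ and $w\in M$, define
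$$X^{(k)}=\{q(x)+t\,\beta(x,v(w))=0\}\subset\bP(E\oplus M)\times\bA^1.$$
Every fiber is a divisor in $\bP(E\oplus M)$, so this is a flat projective family of fourfolds. Rescaling $w$ shows that the fibers over $t\neq0$ are isomorphic to each other.

We check that $X^{(k)}_1$ is smooth. The homomorphisms $M_s\to\ker\beta_s$, for $s\in S$, form a subset of codimension three in the total space of $\mathcal{H}om(M,E)$. The general section $v$ misses this subset. Hence the linear form $\beta(\,\cdot\,,v(w))$ is non-zero whenever $w\neq0$.

By Bertini's theorem, it is enough to check smoothness along the base locus of the linear system spanned by $q(x)$ and the sections $\beta(x,v'(w))$, for all $v':M\to E$. At a base point we have $w=0$ or $x\in\ker\beta$. The intersection of $X^{(k)}_1$ with the divisor $\{w=0\}$ is the smooth threefold $Q$, so $X^{(k)}_1$ is smooth along it. If $w\neq0$ and $x\in\ker\beta$, then the derivative of the equation with respect to $x$ is $\beta(\,\cdot\,,v(w))\neq0$. Thus $X^{(k)}_1$ is smooth.

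It is connected, since its fibers over $S$ are quadric surfaces. Its equation is linear in $w$, so the projection to $\bP(E)$ is birational. Therefore $X^{(k)}_1$ is rational.

The special fiber $X^{(k)}_0=\{q(x)=0\}$ is the fiberwise cone over $Q$, with vertex the surface $\Sigma=\{x=0\}$. It is smooth outside $\Sigma$, and it has multiplicity two at every point of $\Sigma$. It is normal, being a hypersurface that is regular in codimension one. The blow-up of $\bP(E\oplus M)$ along $\Sigma$ is a $\bP^1$-bundle over $\bP(E)$, and the strict transform of $X^{(k)}_0$ is the restriction of this bundle to $Q$. This is a resolution. It is crepant by adjunction, since $\Sigma$ has codimension three in $\bP(E\oplus M)$ and the multiplicity is two. So $X^{(k)}_0$ has canonical singularities.

Finally, $X^{(k)}_0$ is birational to $Q\times\bP^1$, so $\theta(X^{(k)}_0)\geq2^{k-1}$. These numbers are unbounded. Hence the varieties $X^{(k)}_0$ are not stably birationally bounded.
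\end{proof}

\end{document}
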